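\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\sign}{sign}

\title{A Strongly Polynomial and Decomposition-invariant\\
Conditional Gradient Algorithm\\ for Separable Convex Quadratic Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Tardos and of Frank and Tardos, a linear function can be minimized over many structured polytopes with a number of arithmetic operations that depends neither on the costs nor on the right-hand sides. For separable convex quadratic functions, the known analogues have one of two limitations:
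\begin{enumerate}
\item the number of operations depends on the size of the quadratic coefficients, or
\item the feasible set is of a special kind, such as a network flow polytope or a base polytope.
\end{enumerate}
We give an algorithm that has neither limitation. It finds an exact minimizer of any separable convex quadratic function:
\begin{enumerate}
\item over $\{x \mid Ax\le b\}$, with a number of operations polynomial in the size of $A$ alone;
\item over any $0/1$ polytope in $\R^n$ given by a linear optimization oracle, with $\poly(n)$ oracle calls and operations;
\item over any submodular flow polytope, in strongly polynomial time.
\end{enumerate}
The algorithm is decomposition-invariant, like the conditional gradient method of Garber and Meshi. Its steps are defined by the coordinates and the minimal face of the iterate. The analysis shows that the minimizers associated with the faces, although possibly exponential in number, lie at only polynomially many scales of distance from the optimum.
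\end{abstract}

\section{Introduction}

How much harder is convex optimization than linear optimization over the same polytope $\mP$? The most basic nonlinear case is
\begin{equation}\label{eq:problem}
\min_{x\in\mP}\ f(x):=\sum_{i=1}^n\Big(\tfrac12 d_ix_i^2+c_ix_i\Big),\qquad d\ge 0 .
\end{equation}
It includes weighted Euclidean projection, capacitated electrical flows and quadratic resource allocation. Problem \eqref{eq:problem} has a rational solution, which can be found in polynomial time \cite{KTK}. We ask whether it can be found in \emph{strongly} polynomial time.

For linear objectives there are two general theorems. Tardos \cite{Tardos} showed that a linear program with constraints $Ax\le b$ can be solved with a number of operations polynomial in the size of $A$. Frank and Tardos \cite{FT} showed that any polynomial algorithm for linear optimization over a $0/1$ polytope can be made strongly polynomial. They also gave a strongly polynomial algorithm for submodular flows.

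The search for a quadratic analogue goes back to Granot and Skorin-Kapov \cite{GS}, who extended Tardos' method to strictly convex quadratic programs. Their bound is independent of $b$ and $c$, but depends on the size of the quadratic coefficients. Hochbaum and Shanthikumar \cite{HS} reduced separable convex optimization to linear optimization when $A$ has small subdeterminants, with a bound that depends on $b$ and on the accuracy. Hochbaum \cite{Hoc94} showed that strongly polynomial algorithms do not exist for general separable convex objectives, and left the quadratic case open; see also the survey \cite{Hoc07}. Positive answers are known for a single base polytope \cite{Fujishige} and for series-parallel networks \cite{Tamir}, among other special sets. V\'egh \cite{Vegh} settled the case of network flows. To the best of our knowledge, the question has remained open in the generality of either linear theorem. This includes totally unimodular systems, non-bipartite matchings, matroid intersection and submodular flows.

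Conditional gradient methods \cite{FW} are another way of reducing convex optimization to linear optimization, and suitable variants converge linearly over polytopes \cite{GH}. Garber and Meshi \cite{GM} showed that, on structured polytopes, the steps can be defined by the minimal face of the iterate, with no reference to a decomposition into vertices. The distance to the optimum can then be charged to the support of the optimal solution. Their method was developed further in \cite{BZ,Garber26}. Its iteration bound grows with the condition number of $f$ and with the required accuracy.

In this paper we prove the quadratic analogues of both linear theorems. Table \ref{tab} compares the result with earlier work.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|c|}\hline
Paper & Feasible set & Objective & Independent of\\ \hline
Tardos \cite{Tardos} & $Ax\le b$ & linear & $b,c$\\ \hline
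Frank \& Tardos \cite{FT} & $0/1$ polytopes, submod.\ flows & linear & $b,c$\\ \hline
Granot \& Skorin-Kapov \cite{GS} & $Ax\le b$ & strictly convex quad. & $b,c$\\ \hline
V\'egh \cite{Vegh} & network flows & separable quad. & $b,c,d$\\ \hline
This paper & all of the above & separable quad. & $b,c,d$\\ \hline
\end{tabular}
\caption{Exact algorithms. The last column lists the data whose size does not affect the number of arithmetic operations.}\label{tab}
\end{table}

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the tools and fixes the setting. Section \ref{sec:approach} presents the algorithm and the main theorem. Section \ref{sec:examples} verifies our assumptions for three classes of polytopes. Section \ref{sec:analysis} proves the theorem, which concerns $d>0$. Section \ref{sec:ext} treats vanishing quadratic coefficients, unbounded polyhedra and some non-separable objectives.

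\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the $\ell_\infty$ norm and $\card(x)$ for the number of non-zero entries of $x$. An \emph{operation} is an addition, subtraction, multiplication, division or comparison of rational numbers. The \emph{size} of a rational number is its encoding length.

\begin{definition}
An algorithm is strongly polynomial if its number of operations and oracle calls is polynomial in the dimensions of the instance, and all numbers it computes have size polynomial in the size of the instance.
\end{definition}

\begin{definition}
Two positive numbers are $\Gamma$-close if their ratio lies in $[1/\Gamma,\Gamma]$. A set $S\subset\R_+$ has $h$ scales of width $\Gamma$ if there are at most $h$ positive numbers, called scales, such that every non-zero element of $S$ is $\Gamma$-close to one of them.
\end{definition}

\begin{lemma}[Frank and Tardos \cite{FT}]\label{lem:FT}
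Given $w\in\Q^k$ and a positive integer $G$, the following can be computed with $\poly(k,\log G)$ operations on numbers of polynomial size:
\begin{enumerate}
\item[(a)] a vector $\bar w\in\Z^k$ with $\|\bar w\|\le 2^{4k^3}(G+1)^{k(k+2)}$, such that $\sign(\bar w\cdot g)=\sign(w\cdot g)$ for all $g\in\Z^k$ with $\|g\|_1\le G$;
\item[(b)] at most $k$ scales of width $2^{k^2+1}(4G)^k$ for the set $\{|w\cdot g| : g\in\Z^k,\ \|g\|_1\le G\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the main theorem of \cite{FT}. Part (b) comes from the decomposition used there, which we recall. Let $w\neq0$ and $Q=2^{k^2}(4G)^k$. Approximate $w/\|w\|$ to within $1/(4GQ)$ by binary search, and apply simultaneous Diophantine approximation \cite{LLL} with error $1/(4G)$. This gives an integer $1\le q\le Q$ and $v\in\Z^k$ with $\big\|qw/\|w\|-v\big\|\le 1/(2G)$.

Put $w'=w-(\|w\|/q)v$. Then $w'_i=0$ whenever $w_i\in\{0,\pm\|w\|\}$, so $\card(w')<\card(w)$. Also $|w'\cdot g|\le\|w\|/(2q)$. If $v\cdot g\ne0$, it follows that $\|w\|/(2Q)\le|w\cdot g|\le G\|w\|$. If $v\cdot g=0$, then $w\cdot g=w'\cdot g$. We therefore output the scale $\|w\|$ and continue with $w'$. Each round multiplies the common denominator by at most $Q$.
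\end{proof}

\subsection{Setting}\label{sec:setting}
We consider Problem \eqref{eq:problem} over a non-empty polytope
\[
\mP=\{x\in\R^n \mid a_j\cdot x\le b_j,\ j\in[m]\},\qquad a_j\in\Z^n,\ b_j\in\Z .
\]
The inequalities need not be listed, and $m$ may be exponential. The vectors $c,d$ are rational. Until Section \ref{sec:ext} we assume $d>0$, so that the minimizer $x^*$ is unique. For $y\in\mP$, let $F(y)$ be the minimal face of $\mP$ that contains $y$. A vector $g$ is \emph{feasible at $y$} if $a_j\cdot g\le0$ for every inequality $j$ that is tight at $y$.

We make the following assumptions, for a known integer $L\ge1$ and some $h$:
\begin{itemize}
\item \textbf{Small normals.} $\|a_j\|_1\le 2^L$ for all $j$.
\item \textbf{Few scales of slack.} For every rational $x\in\mP$, the set $\{b_j-a_j\cdot x : j\in[m]\}$ has $h$ scales of width $2^L$.
\item \textbf{Linear oracle.} Given $z,p\in\Q^n$, $q\in\Q_+^n$ and $u\in(\Q_+\cup\{\infty\})^n$, we can solve the linear program
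\begin{equation}\label{eq:oracle}
\min\Big\{p\cdot y+\sum_i q_i|y_i-z_i| \ \Big|\ y\in\mP,\ |y_i-z_i|\le u_i\ \ \forall i\Big\}
\end{equation}
whenever it is feasible.
\item \textbf{Face oracle.} Given $y\in\mP$, we can find at most $n$ linear equations, of polynomial size, that define $\aff F(y)$.
\end{itemize}
For a $0/1$ polytope, all four follow from ordinary linear optimization (Section \ref{sec:examples}).

We use the following integers, each of size $O(n^2L)$:
\[
\kappa=2^{nL},\qquad K=n\kappa,\qquad N=2^{n^2+1}(4K)^nK,\qquad B=72K^6N^4 .
\]

\subsection{Short directions and slopes}
Let $\mG=\{g\in\Z^n \mid 0<\|g\|\le\kappa\}$, and note that $\|g\|_1\le K$ for $g\in\mG$. Put $\|g\|_d=\sum_id_i|g_i|$. The \emph{slope} of $f$ at $x$ along $g\neq0$ is
\[
\theta(x,g)=\frac{\nabla f(x)\cdot g}{\|g\|_d}.
\]
This normalization makes slopes comparable with distances. Whatever $d$ is,
\begin{equation}\label{eq:lip}
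|\theta(x,g)-\theta(y,g)|\le\|x-y\| .
\end{equation}
The next lemma is the sign-compatible decomposition behind the proximity theorems of \cite{CGST,HS}.

\begin{lemma}\label{lem:conf}
Let $x,y\in\R^n$. We can write $y-x=\sum_{l=1}^k\alpha_lg_l$ with $k\le n$, $\alpha_l>0$ and $g_l\in\mG$. In particular $\|y-x\|\le K\max_l\alpha_l$. The pairs $(\alpha,g)=(\alpha_l,g_l)$, which we call the components of $y-x$, can be chosen to satisfy:
\begin{enumerate}
\item[(a)] if $a\in\{a_1,\dots,a_m,e_1,\dots,e_n\}$ and $a\cdot g\neq0$, then $a\cdot(y-x)$ has the sign of $a\cdot g$ and absolute value at least $\alpha$;
\item[(b)] $\theta(y,g)-\theta(x,g)\ge\alpha$;
\item[(c)] if $x,y\in\mP$, then $g$ is feasible at $x$ and $-g$ is feasible at $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the cone of all $g$ such that, for each $a$ listed in (a), the number $a\cdot g$ is zero or has the sign of $a\cdot(y-x)$. This cone contains $y-x$. It lies in an orthant, so it is pointed. Hence $y-x$ is a positive combination of at most $n$ of its extreme rays. Each extreme ray is orthogonal to $n-1$ independent listed vectors. By Cramer's rule and Hadamard's inequality it is generated by a vector of $\mG$.

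In the sum $a\cdot(y-x)=\sum_l\alpha_l\,a\cdot g_l$ there is no cancellation, and each $a\cdot g_l$ is an integer. This gives (a). Taking $a=e_i$, we get
\[
(\nabla f(y)-\nabla f(x))\cdot g=\sum_id_i(y_i-x_i)g_i\ge\alpha\|g\|_d ,
\]
which is (b). For (c), if $j$ is tight at $x$ then $a_j\cdot(y-x)\le0$, so $a_j\cdot g\le0$. The argument at $y$ is symmetric.
\end{proof}

A solution of \eqref{eq:oracle} is \emph{basic} if it satisfies $n$ independent equations from the list
\begin{equation}\label{eq:basic}
a_j\cdot y=b_j,\qquad y_i=z_i,\qquad y_i=z_i\pm u_i .
\end{equation}

\begin{observation}\label{obs:basic}
In \eqref{eq:oracle} we may assume that $p,q$ are integer vectors of size $\poly(n,L)$, and that the minimizer is unique and basic for every feasible choice of $z,u$.
\end{observation}
\begin{proof}
The one-sided derivative of a separable convex function is additive over directions in a common orthant. By Lemma \ref{lem:conf}, a feasible point is therefore optimal if and only if the derivative is non-negative along every $g\in\mG$ that is a feasible direction for \eqref{eq:oracle}. If all these derivatives are positive, the point is the unique minimizer. Each derivative equals $p\cdot g+q\cdot g'$, where $g_i'=\pm g_i$.

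Let $(\bar p,\bar q)$ be given by Lemma \ref{lem:FT}(a) with $G=2K$. Put $E=\kappa+1$ and $e=(1,E,\dots,E^{n-1})$, so that $0<|e\cdot g|<E^n$ for $g\in\mG$. Replace $(p,q)$ by $(E^n\bar p+e,\,E^n\bar q)$. Negative derivatives stay negative, and no derivative is zero. So the new minimizer is unique, and it is optimal for the old costs. The objective is linear on each orthant centered at $z$, so a unique minimizer is basic.
\end{proof}

\section{Our Approach}\label{sec:approach}

We first recall the method of \cite{GM} and explain what separates it from a strongly polynomial algorithm. We then present our algorithm.

\subsection{Decomposition-invariant steps and two obstacles}

Suppose that $\mP=\{x\ge0 \mid Ax=b\}$ has $0/1$ vertices. The method of \cite{GM} takes pairwise steps $x\gets x+\eta(v^+-v^-)$. Here $v^+$ minimizes $\nabla f(x)\cdot v$ over $\mP$, and $v^-$ maximizes it over $F(x)$. The vertex $v^-$ is found by modifying the linear oracle coordinate by coordinate, so no decomposition of $x$ is stored. The step-sizes are powers of two fixed in advance. For Problem \eqref{eq:problem} the method reaches error $\epsilon$ in a number of iterations proportional to $\card(x^*)\cdot(\max_id_i/\min_id_i)\cdot\log(1/\epsilon)$. The last two factors depend on the numerical data, for different reasons.

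\paragraph{Conditioning}
Moving weight $\eta$ between two vertices changes every affected coordinate by $\eta$, so the largest $d_i$ limits the step. We also modify the oracle coordinate-wise, and give each coordinate its own bound or penalty, as in \eqref{eq:oracle}. These can be matched to $d$, and then the rate no longer involves the condition number. Such a step could not be described by bounds on the weights of a stored decomposition.

\paragraph{Empty scales}
A linearly convergent method passes through every scale of distance, and the number of scales before the optimal face is identified depends on the data. We skip the uninformative scales by minimizing $f$ over the affine hull of the current face. As in \cite{GM}, we charge the remaining distance to quantities that belong to $x^*$ alone. In our case these are its slacks and its slopes, and both have few scales.

\subsection{A strongly polynomial conditional gradient method}

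For a non-empty face $F$, let $z_F$ be the minimizer of $f$ over $\aff F$. It solves a linear system, and it may lie outside $\mP$. For $z\in\R^n$ and $t>0$, let
\[
Y(z,t)\in\arg\min_{y\in\mP}\ \nabla f(z)\cdot y+t\|y-z\|_d .
\]
This takes one call to the linear oracle, and plays the role of the pairwise step. Increasing coordinate $i$ is priced at the partial derivative at $z_i+t$, and decreasing it is priced at the partial derivative at $z_i-t$. Only a few values of $t$ need to be tried, for the following reason.

\begin{observation}[scales of the slopes]\label{obs:T}
For every $z\in\Q^n$ we can compute, with $\poly(n,L)$ operations, a non-empty set $T(z)$ of at most $n^2$ scales of width $N$ for the set $\{|\theta(z,g)| : g\in\mG\}$.
\end{observation}
\begin{proof}
If $\nabla f(z)=0$, take $T(z)=\{1\}$. Otherwise apply Lemma \ref{lem:FT}(b) to $\nabla f(z)$ with $G=K$. Let $T(z)$ consist of all $\lambda/d_i$, where $\lambda$ is one of the resulting scales and $i\in[n]$. If $i$ maximizes $d_i$ over the support of $g$, then $d_i\le\|g\|_d\le Kd_i$. The claim follows.
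\end{proof}

Each phase of Algorithm \ref{alg:main} estimates the distance to $x^*$, reduces it by conditional gradient steps (Algorithm \ref{alg:cg}), and then moves to the minimizer associated with a face.

\begin{algorithm}[H]
\caption{Exact Decomposition-invariant Conditional Gradient}\label{alg:main}
\begin{algorithmic}[1]
\STATE $z_0\gets0$
\FOR{$s=0,1,\dots$}
\STATE $C\gets\{(2N\tau,\,2N\tau) : \tau\in T(z_s)\}\cup\{(\min T(z_s)/(2N),\ 0)\}$
\STATE for each $(t,t')\in C$, compute $y=Y(z_s,t)$ and $r=K(t'+\|y-z_s\|)$
\STATE let $(x_s,r_s)$ be the pair $(y,r)$ with the smallest $r$; if $r_s=0$, return $x_s$
\STATE $\delta_s\gets r_s/B$
\STATE $x_s'\gets$ the output of Algorithm \ref{alg:cg} on $(x_s,\delta_s)$
\STATE $y_s\gets Y(x_s',3K\delta_s)$
\STATE $z_{s+1}\gets z_{F(y_s)}$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{Conditional Gradient with Coordinate-wise Dyadic Steps}\label{alg:cg}
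\begin{algorithmic}[1]
\STATE input: $x\in\mP$ and $\delta>0$
\STATE get $(\bar p,\bar d)$ from Lemma \ref{lem:FT}(a), applied to $(\nabla f(x),\delta d)$ with $G=K(B+1)$
\STATE define $\bar f(\xi)=\bar p\cdot\xi+\frac12\sum_i\bar d_i\xi_i^2$, and set $\xi\gets0$
\STATE let $\omega_i$ be the least of $1,2,4,\dots$ with $\omega_i^2\ge\bar d_i$
\STATE let $\eta$ be the least of $1,2,4,\dots$ with $\eta^2\ge8(B+K)\|\bar p\|_1$
\WHILE{$\eta>1$}
\FOR{$64n$ iterations}
\STATE $v\gets\arg\min\{\nabla\bar f(\xi)\cdot v \mid x+\delta v\in\mP,\ |v_i-\xi_i|\le\eta/\omega_i\ \ \forall i\}$
\STATE $\xi\gets\xi+(v-\xi)/(32n)$
\ENDFOR
\STATE $\eta\gets\eta/2$
\ENDWHILE
\STATE return $x+\delta\xi$
\end{algorithmic}
\end{algorithm}

Our main result is the following.

\begin{theorem}\label{thm:main}
In the setting of Section \ref{sec:setting}, Algorithm \ref{alg:main} returns $x^*$ within $h+n^2+2$ phases. Each phase makes $O(n^5L)$ calls to the linear oracle, at most one call to the face oracle, and $\poly(n,L)$ further operations. All numbers have size polynomial in $n$, $L$ and the largest size of an entry of $b,c,d$.
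\end{theorem}

Together with Sections \ref{sec:examples} and \ref{sec:ext}, the theorem gives the results announced in the abstract.

\begin{corollary}\label{cor:main}
For all rational $c$ and $d\ge0$, Problem \eqref{eq:problem} can be solved exactly, using numbers of polynomial size:
\begin{enumerate}
\item over $\{x \mid Ax\le b\}$, for integer $A$ and rational $b$, with a number of operations polynomial in the size of $A$;
\item over a $0/1$ polytope in $\R^n$, with $\poly(n)$ operations and $\poly(n)$ calls to a linear optimization oracle, each with a cost vector of size $\poly(n)$;
\item over a submodular flow polytope, in strongly polynomial time.
\end{enumerate}
\end{corollary}

Some comments on the result and on its sources are in order.
\begin{itemize}
\item The proof uses the assumption on slacks only at $x^*$. For a polytope $\{x\ge0 \mid Ax=b\}$ we may therefore replace $h$ by $\card(x^*)$, the parameter of \cite{GM}.
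\item The closest earlier algorithm is that of V\'egh \cite{Vegh}. It also alternates scaling phases with an exact solution on a subspace, followed by a jump in scale. It relies on shortest paths and minimum ratio cycles, and on networks it is much faster than ours. We have not tried to optimize our exponents.
\item The convergence argument for Algorithm \ref{alg:cg} is that of Garber and Hazan \cite{GH} for local linear oracles. Minimization over affine hulls goes back to Wolfe \cite{Wolfe}. Replacing a separable objective by a smaller equivalent one on a grid is known in integer programming \cite{EHKKLO}. Counting the scales of small integer combinations appears in the analysis of the discrete Newton method \cite{Radzik,GGJ}.
\item Neither restriction on $f$ can simply be dropped. General separable convex objectives are excluded by \cite{Hoc94}. A strongly polynomial algorithm for general convex quadratics, even over the unit simplex, would give one for all linear programs \cite{DHR}.
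\end{itemize}

\section{Examples of Polytopes}\label{sec:examples}

We verify the assumptions of Section \ref{sec:setting} for each class in Corollary \ref{cor:main}.

\paragraph*{Explicit systems}
Let $\mP=\{x \mid Ax\le b\}$ be bounded, with $m$ rows and integer data. We take $h=m$, and $L$ is bounded by the size of $A$. With extra variables for $|y_i-z_i|$, Problem \eqref{eq:oracle} is a linear program whose matrix consists of $A$ and signed identity blocks. Tardos' algorithm \cite{Tardos} solves it with a number of operations polynomial in the size of $A$. The face oracle returns a maximal independent set of tight rows.

\paragraph*{Polytopes given by linear optimization}
Suppose that $\mP$ has some description with $\|(a_j,b_j)\|_1\le2^\beta$. We are given only $\beta$ and an oracle that minimizes linear functions over $\mP$. Every $0/1$ polytope has such a description with $\beta=\poly(n)$. Examples are the polytopes of matchings in general graphs, of common independent sets of two matroids, and of stable sets in perfect graphs.

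Call a number \emph{small} if it has size $\poly(n,\beta)$. We use the following facts from \cite[Chapter 6]{GLS}. For polyhedra defined by small inequalities, linear optimization and separation reduce to each other in oracle-polynomial time. Either oracle also yields the affine hull in oracle-polynomial time. We apply these facts only to small inputs.

The slacks at $x$ are the numbers $(x,1)\cdot(-a_j,b_j)$. By Lemma \ref{lem:FT}(b), the first two assumptions hold with $h=n+1$ and $L=\poly(n,\beta)$.

For the face oracle, apply Lemma \ref{lem:FT}(a) to $(y,1)$ with $G=2^\beta$, and divide by the last entry. The result is a small point $\tilde y\in\mP$ with the same tight inequalities as $y$. The polytope $\mP\cap(2\tilde y-\mP)$ has affine hull $\aff F(y)$, and we can separate over it. So we can compute this affine hull.

For the linear oracle, let $p,q$ be as in Observation \ref{obs:basic}. Let $w$ consist of $1$, $z$ and the finite entries of $u$. A set $J$ of $n$ independent equations from \eqref{eq:basic} defines a point $y_J(w)$, which is linear in $w$. By Cramer's rule, the residual of any equation of \eqref{eq:basic} at $y_J(w)$ has the sign of a linear form in $w$ with small integer coefficients.

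Apply Lemma \ref{lem:FT}(a) to $w$, with $G$ large enough for all these forms, and divide by the first entry. This gives small data $\tilde w$ such that, for every $J$, the residuals at $y_J(\tilde w)$ and at $y_J(w)$ have the same signs. These signs determine feasibility, the feasible directions and the derivatives along them. Hence $y_J(w)$ is optimal for $w$ if and only if $y_J(\tilde w)$ is optimal for $\tilde w$. In particular the small instance is feasible.

We solve the small instance by \cite{GLS}. Its unique solution is $\tilde y=y_J(\tilde w)$ for some $J$. The desired point $y_J(w)$ satisfies the same members of \eqref{eq:basic} as $\tilde y$ does. We recover it from the equations of $\aff F(\tilde y)$ and the coordinate equations satisfied by $\tilde y$, written with the original $z,u$.

\paragraph*{Submodular flows}
Consider a directed graph with node set $V$ and $n$ arcs, with finite integer lower and upper bounds on each arc. Let $\psi:2^V\to\Z$ be a submodular function given by a value oracle, with $\psi(\emptyset)=\psi(V)=0$. The polytope consists of all $x$ within the bounds whose net outflow from each $S\subseteq V$ is at most $\psi(S)$. The intersection of two base polytopes is a special case.

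All normals have entries in $\{0,\pm1\}$. Problem \eqref{eq:oracle} becomes a linear submodular flow problem after we tighten the bounds and split each arc into two parallel arcs. It is therefore solvable in strongly polynomial time \cite{FT}, given strongly polynomial submodular minimization \cite{GLS,IFF}.

Fix $x\in\mP$ and let $\sigma(S)$ be the slack of $S$. The function $\sigma$ is non-negative and submodular. Hence $\sigma(S\cup S')$ and $\sigma(S\cap S')$ are both at most $\sigma(S)+\sigma(S')$. For distinct nodes $i,k$, let $S_{ik}$ minimize $\sigma$ among the sets that contain $i$ and not $k$. Every set $S\ne\emptyset,V$ equals $\bigcup_{i\in S}\bigcap_{k\notin S}S_{ik}$, so
\[
\max_{i\in S,\,k\notin S}\sigma(S_{ik})\ \le\ \sigma(S)\ \le\ |V|^2\max_{i\in S,\,k\notin S}\sigma(S_{ik}).
\]
Thus we may take $h=|V|^2+2n$ and any $L$ with $2^L\ge\max\{n,|V|^2\}$. A related count appears in \cite{GGJ}.

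The tight sets are closed under union and intersection. The smallest one that contains $i$ is $S_i=\{i\}\cup\{k : \sigma(S_{ik})>0\}$, and it is found by submodular minimization. Every tight set is a union of classes $\{k : S_k=S_i\}$. By induction on $|S_i|$, the indicator of each class is a linear combination of the indicators of the sets $S_k$. So the equations of these sets, together with the tight bounds, define $\aff F(x)$. The face oracle returns a maximal independent subset of them.

\section{Analysis}\label{sec:analysis}

We first show that the points $z_F$ lie at few scales of distance from $x^*$. We then show that each phase leaves one of these scales behind. Throughout we use that $\theta(x^*,g)\ge0$ for every $g$ feasible at $x^*$, and that $\theta(z_F,g)=0$ for every $g$ parallel to $F$.

\subsection{Distances from face minimizers to the optimum}

The following lemma is the main step. It is our counterpart of Lemma 2 in \cite{GM}. A component that leaves the face is charged to an inequality that is tight on the face and slack at $x^*$. For a polytope in standard form, this is a coordinate in the support of $x^*$.

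\begin{lemma}\label{lem:key}
The set $\{\|z_F-x^*\| : F \text{ is a non-empty face of }\mP\}$ has $h+n^2$ scales of width $KN$.
\end{lemma}
\begin{proof}
Fix $F$ with $\rho:=\|z_F-x^*\|>0$. Let $\mu$ be the largest of the following numbers:
\begin{itemize}
\item the slacks $b_j-a_j\cdot x^*$, for the inequalities $j$ that are tight on all of $F$;
\item the values $|\theta(x^*,g)|$, for the vectors $g\in\mG$ that are parallel to $F$.
\end{itemize}
A number of the first kind equals $a_j\cdot(z_F-x^*)\le2^L\rho$. A number of the second kind is at most $\rho$, by \eqref{eq:lip}. Hence $\mu\le K\rho$.

Conversely, let $(\alpha,g)$ be a component of $z_F-x^*$. If $g$ is parallel to $F$, then Lemma \ref{lem:conf}(b) gives $\alpha\le\theta(z_F,g)-\theta(x^*,g)\le\mu$. Otherwise $a_j\cdot g\ne0$ for some $j$ that is tight on $F$. Then Lemma \ref{lem:conf}(a) gives $\alpha\le|a_j\cdot(z_F-x^*)|=b_j-a_j\cdot x^*\le\mu$. Hence $\rho\le K\mu$.

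So $\rho$ is $K$-close to a non-zero slack at $x^*$ or to a non-zero absolute slope at $x^*$. The slacks have $h$ scales of width $2^L\le N$ by assumption. The slopes have $n^2$ scales of width $N$ by Observation \ref{obs:T}.
\end{proof}

\subsection{Estimating the distance to the optimum}

\begin{lemma}\label{lem:Y}
Let $z\in\Q^n$, $t>0$, $y=Y(z,t)$ and $\rho=\|z-x^*\|$.
\begin{enumerate}
\item[(a)] If $0\le t'\le t$ and no $g\in\mG$ has $t'<\theta(z,g)\le t$, then $\|y-x^*\|\le K(t'+\|y-z\|)$.
\item[(b)] If no $g\in\mG$ has $t\le|\theta(z,g)|\le\rho$, then $\|y-x^*\|\le K\rho$.
\item[(c)] $\|y-z_{F(y)}\|\le K(t+\|y-z\|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $-g$ is feasible at $y$. The derivative along $-g$ of the objective that defines $y$ is non-negative, and it is at most $-\nabla f(z)\cdot g+t\|g\|_d$. Thus
\begin{equation}\label{eq:opt}
-g\text{ is feasible at }y\quad\Longrightarrow\quad\theta(z,g)\le t .
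\end{equation}

(a) Let $(\alpha,g)$ be a component of $y-x^*$. By Lemma \ref{lem:conf}(c) and \eqref{eq:opt}, we have $\theta(x^*,g)\ge0$ and $\theta(z,g)\le t$. The hypothesis then gives $\theta(z,g)\le t'$. By Lemma \ref{lem:conf}(b) and \eqref{eq:lip},
\[
\alpha\le\theta(y,g)\le t'+\|y-z\| .
\]

(b) It suffices to show that every component $(\alpha,g)$ of $y-x^*$ has $\alpha\le\rho$. Suppose that $\alpha>\rho$. For each $i$ in the support of $g$, the difference $y_i-x_i^*$ has the sign of $g_i$, and $|y_i-x_i^*|\ge\alpha>|z_i-x_i^*|$. So $y_i-z_i$ is non-zero and has the sign of $g_i$. The derivative along the feasible direction $-g$ is therefore exactly $-\nabla f(z)\cdot g-t\|g\|_d$. It is non-negative, so $\theta(z,g)\le-t$. On the other hand, $\theta(z,g)\ge\theta(x^*,g)-\rho\ge-\rho$. This contradicts the hypothesis.

(c) Let $F=F(y)$, and let $(\alpha,g)$ be a component of $y-z_F$. Every inequality $j$ that is tight at $y$ has $a_j\cdot(y-z_F)=0$, and hence $a_j\cdot g=0$. So $g$ is parallel to $F$, and $-g$ is feasible at $y$. By Lemma \ref{lem:conf}(b), \eqref{eq:lip} and \eqref{eq:opt}, we get $\alpha\le\theta(y,g)\le t+\|y-z\|$.
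\end{proof}

From now on let $\rho_s=\|z_s-x^*\|$.

\begin{lemma}\label{lem:estimate}
In every phase, $\|x_s-x^*\|\le r_s\le4KN^2\rho_s$.
\end{lemma}
\begin{proof}
Every pair $(t,t')\in C$ satisfies the hypothesis of Lemma \ref{lem:Y}(a). This is trivial when $t'=t$. For the remaining pair it holds because every non-zero $|\theta(z_s,g)|$ is at least $\min T(z_s)/N>t$. This proves the first inequality.

For the second, let $\theta^\circ$ be the largest value $|\theta(z_s,g)|$, $g\in\mG$, that does not exceed $\rho_s$. Set $\theta^\circ=0$ if there is no such value. If $\theta^\circ=0$, choose the pair with $t'=0$. Otherwise choose $\tau\in T(z_s)$ that is $N$-close to $\theta^\circ$, and take $t=t'=2N\tau$.

In both cases $t>\theta^\circ$ and $t'\le2N^2\rho_s$. Since $t>\theta^\circ$, Lemma \ref{lem:Y}(b) applies, and it gives $\|y-z_s\|\le(K+1)\rho_s$. Therefore
\[
r_s\le K(2N^2+K+1)\rho_s\le4KN^2\rho_s . \qedhere
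\]
\end{proof}

\subsection{Bounding the error of Algorithm \ref{alg:cg}}

In this subsection we assume that the input of Algorithm \ref{alg:cg} satisfies $\|x-x^*\|\le B\delta$. Rounding preserves the signs of the entries, so every $\bar d_i$ is a positive integer. Let $\bar\xi$ be the minimizer of $\bar f$ over $(\mP-x)/\delta$, and put $\bar x=x+\delta\bar\xi$.

\begin{lemma}\label{lem:round}
$\|\bar x-x^*\|\le K\delta$.
\end{lemma}
\begin{proof}
It suffices to show that every component $(\alpha,g)$ of $\bar x-x^*$ has $\alpha<\delta$. Suppose that $\alpha\ge\delta$. Let $\xi^*=(x^*-x)/\delta$. Define $k\in\Z^n$ by $k_i=\lceil\xi_i^*\rceil$ if $g_i\ge0$, and $k_i=\lfloor\xi_i^*\rfloor$ otherwise. Then $\|k\|\le B$ and $(k_i-\xi_i^*)g_i\ge0$ for all $i$. Since $g$ is feasible at $x^*$,
\[
\nabla f(x)\cdot g+\sum_i\delta d_i\,k_ig_i=\nabla f(x+\delta k)\cdot g\ge\nabla f(x^*)\cdot g\ge0 .
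\]
The left side is the inner product of $(\nabla f(x),\delta d)$ with an integer vector of $\ell_1$ norm at most $K(B+1)$. Rounding preserves its sign, so $\nabla\bar f(k)\cdot g\ge0$.

For $i$ in the support of $g$, the difference $\bar\xi_i-\xi_i^*$ has the sign of $g_i$ and absolute value at least $\alpha/\delta\ge1$. Since $|k_i-\xi_i^*|<1$, we get $(\bar\xi_i-k_i)g_i>0$. Hence $\nabla\bar f(\bar\xi)\cdot g>\nabla\bar f(k)\cdot g\ge0$. But $-g$ is feasible at $\bar x$, which contradicts the optimality of $\bar\xi$.
\end{proof}

\begin{lemma}\label{lem:cg}
Algorithm \ref{alg:cg} makes $O(n^5L)$ calls to the linear oracle and returns a point $x'\in\mP$ with $\|x'-x^*\|\le2K\delta$.
\end{lemma}
\begin{proof}
Each subproblem is an instance of \eqref{eq:oracle} with $z=x+\delta\xi$, $q=0$ and $u_i=\delta\eta/\omega_i$. Each update is a convex combination, so $x+\delta\xi\in\mP$ throughout.

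Let $\Delta=\bar f(\xi)-\bar f(\bar\xi)$. We show that $\Delta\le\eta^2/8$ at all times. By Lemma \ref{lem:round} we have $\|\bar\xi\|\le B+K$, so initially $\Delta\le\|\bar p\|_1(B+K)\le\eta^2/8$.

Suppose that the bound holds before a step. First-order optimality of $\bar\xi$ gives
\begin{equation}\label{eq:growth}
\tfrac12\sum_i\bar d_i(\xi_i-\bar\xi_i)^2\le\Delta .
\end{equation}
Since $\omega_i^2<4\bar d_i$, it follows that $|\xi_i-\bar\xi_i|\le\eta/\omega_i$. So $\bar\xi$ is feasible for the subproblem, and
\[
\nabla\bar f(\xi)\cdot(v-\xi)\le\nabla\bar f(\xi)\cdot(\bar\xi-\xi)\le-\Delta .
\]
Since $\omega_i^2\ge\bar d_i$, we also have $\sum_i\bar d_i(v_i-\xi_i)^2\le n\eta^2$. With $\gamma=1/(32n)$, the error after the step is at most
\[
(1-\gamma)\Delta+\frac{\gamma^2n\eta^2}{2}=(1-\gamma)\Delta+\gamma\,\frac{\eta^2}{64}.
\]
Thus a step preserves the bound. After $64n$ steps,
\[
\Delta\le\frac{\eta^2}{64}+e^{-2}\cdot\frac{7\eta^2}{64}\le\frac{(\eta/2)^2}{8},
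\]
so the bound still holds after $\eta$ is halved.

At the end $\eta=1$. Then \eqref{eq:growth} and $\bar d_i\ge1$ give $\|\xi-\bar\xi\|\le1/2$. By Lemma \ref{lem:round}, $\|x'-x^*\|\le K\delta+\delta/2\le2K\delta$.

Finally, $\log(K(B+1))=O(n^2L)$, so the entries of $\bar p$ have size $O(n^4L)$ by Lemma \ref{lem:FT}(a). Hence $\eta$ is halved $O(n^4L)$ times.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
By Lemma \ref{lem:estimate}, if the algorithm stops then it returns $x^*$, and it does stop in any phase with $\rho_s=0$.

Consider a phase in which it does not stop, and write $\delta=\delta_s$. We have $\|x_s-x^*\|\le r_s=B\delta$, so Lemma \ref{lem:cg} gives $\|x_s'-x^*\|\le2K\delta$. This is less than $t=3K\delta$, so the hypothesis of Lemma \ref{lem:Y}(b) holds vacuously at $x_s'$. Therefore
\[
\|y_s-x^*\|\le2K^2\delta,\qquad\|y_s-x_s'\|\le4K^2\delta .
\]
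By Lemma \ref{lem:Y}(c), $\|z_{s+1}-y_s\|\le K(3K\delta+4K^2\delta)\le7K^3\delta$. Using Lemma \ref{lem:estimate} again,
\begin{equation}\label{eq:contract}
\rho_{s+1}\le9K^3\delta\le\frac{36K^4N^2}{B}\,\rho_s=\frac{\rho_s}{2K^2N^2}.
\end{equation}

For $s\ge1$ the point $z_s$ has the form $z_F$. By Lemma \ref{lem:key}, each positive $\rho_s$ with $s\ge1$ is $KN$-close to one of $h+n^2$ fixed numbers. By \eqref{eq:contract}, no two of them are $KN$-close to the same number. So at most $h+n^2$ phases have $s\ge1$ and $\rho_s>0$, and there are at most $h+n^2+2$ phases in total.

The bounds on the work in a phase follow from Observations \ref{obs:basic} and \ref{obs:T} and Lemmas \ref{lem:FT} and \ref{lem:cg}. The point $z_{s+1}$ is computed by Gaussian elimination, which is strongly polynomial \cite{Edmonds}.

It remains to bound the sizes of the numbers. Only $z_s$ is passed from one phase to the next. For $s\ge1$ it minimizes $f$ subject to at most $n$ of the equations $a_j\cdot z=b_j$. By Cramer's rule, its size has a polynomial bound that does not depend on $s$. By Observation \ref{obs:basic} all oracle answers are basic, so such a bound also holds for $T(z_s)$, $x_s$, $r_s$ and $\delta_s$.

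In Algorithm \ref{alg:cg}, start from a common denominator of $x$ and the numbers $\delta/\omega_i$. A basic solution multiplies it by a determinant of absolute value at most $\kappa$, and the update multiplies it by $32n$. So the size of the denominator of $x+\delta\xi$ grows by $O(nL)$ per step. These points lie in $\mP$, so their magnitude is at most that of a vertex. Hence they have polynomial size, and so does $y_s$.
\end{proof}

\section{Extensions}\label{sec:ext}

The first two extensions complete the proof of Corollary \ref{cor:main}. The third covers some objectives that are not separable.

\subsection{Relaxing the strict convexity of the objective}\label{sec:zero}

Let $d\ge0$. After multiplying $f$ by the product of the denominators, we may assume that $c,d$ are integer vectors. Compute $M=\max_{x\in\mP}\|x\|$ with $2n$ oracle calls, and set
\[
W=2^L(M+1)+\|c\|+\|d\|+1,\qquad H=K\,(2n)!\,W^{2n+1},\qquad\varepsilon=1/H .
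\]
This takes $\poly(n,L)$ operations, and $\varepsilon$ has polynomial size. For $\lambda>0$ let $f_\lambda(x)=f(x)+\frac\lambda2\sum_ix_i^2$. Use Theorem \ref{thm:main} to find the minimizer $x_\varepsilon$ of $f_\varepsilon$ over $\mP$, and let $F=F(x_\varepsilon)$.

\begin{lemma}\label{lem:zero}
Some point of $F$ minimizes $f$ both over $\mP$ and over $\aff F$.
\end{lemma}
\begin{proof}
Inequalities that are nowhere tight on $\mP$ are redundant, and we discard them. The others have $|b_j|\le2^LM$.

Let $z(\lambda)$ minimize $f_\lambda$ over $\aff F$. Its optimality conditions, written with a maximal independent set of inequalities tight on $F$, form a linear system of order at most $2n$. This system is non-singular for all $\lambda>0$. By Cramer's rule $z_i(\lambda)=\pi_i(\lambda)/\pi_0(\lambda)$, for integer polynomials whose coefficient vectors have $\ell_1$ norm at most $(2n)!\,W^{2n}$. The polynomial $\pi_0$ has no positive root.

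Consider the quantities
\[
b_j-a_j\cdot z(\lambda)\quad\text{for all }j,\qquad\nabla f_\lambda(z(\lambda))\cdot g\quad\text{for all }g\in\mG\text{ feasible at }x_\varepsilon .
\]
They are non-negative at $\lambda=\varepsilon$, because $z(\varepsilon)=x_\varepsilon$. After multiplication by $\pi_0(\lambda)$, each is an integer polynomial with coefficient norm at most $H$. A non-zero polynomial of this kind has no root in $(0,1/H]$, since its lowest-order term dominates the rest. So all the quantities are non-negative on $(0,\varepsilon]$.

For such $\lambda$ it follows that $z(\lambda)\in F$. Every direction feasible at $z(\lambda)$ is then feasible at $x_\varepsilon$. By Lemma \ref{lem:conf}(c), $z(\lambda)$ minimizes $f_\lambda$ over $\mP$. Any limit point of $z(\lambda)$ as $\lambda\to0$ has the required properties.
\end{proof}

We now solve a linear system to find some minimizer $z$ of $f$ over $\aff F$. All such minimizers agree in the coordinates with $d_i>0$. We then minimize $c\cdot y$ over the points $y\in\mP$ that agree with $z$ in these coordinates. This is one call to the linear oracle, with $u_i\in\{0,\infty\}$. The point of Lemma \ref{lem:zero} is feasible for this call, so the answer minimizes $f$ over $\mP$. Together with Section \ref{sec:examples}, this proves parts 2 and 3 of Corollary \ref{cor:main}.

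\subsection{Unbounded polyhedra}

For part 1, rescale $x$ and $f$ so that all data are integers, and test feasibility by \cite{Tardos}. Let $W_0\ge1$ bound the absolute values of all data, and put $M_0=(n+m)!\,W_0^{n+m}$. Suppose that a minimizer exists, and let $I$ be its set of tight rows. The linear system
\[
Ax\le b,\qquad A_Ix=b_I,\qquad\nabla f(x)+A_I^\top\mu=0,\qquad\mu\ge0
\]
is then solvable, and each of its solutions gives a minimizer. By Cramer's rule it has a solution with $\|x\|\le M_0$. In the same way, a non-empty polyhedron $\{x \mid Ax\le b\}$ has a point with $\|x\|\le M_0$.

We add the bounds $|x_i|\le M_0$ and find a minimizer $\hat x$ of the bounded problem. One more linear program tests whether $\hat x$ minimizes $\nabla f(\hat x)\cdot y$ over the original polyhedron. If it does, $\hat x$ is optimal. Otherwise the original problem has no minimizer. This completes the proof of Corollary \ref{cor:main}.

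\subsection{Weighted sums of squares of linear forms}

Consider $f(x)=c\cdot x+\frac12\sum_{k=1}^rd_k(R_k\cdot x)^2$, where $d\ge0$ and the $R_k$ are the rows of an integer matrix $R$. This function is separable on the lifted set $\{(x,Rx) \mid x\in\mP\}$. Linear optimization over the lifted set is linear optimization over $\mP$. So parts 1 and 2 of Corollary \ref{cor:main} hold for $f$, with bounds that are also polynomial in the size of $R$. They remain independent of $b$, $c$ and $d$.

In particular, let $Q$ be any symmetric rational matrix with $Q_{ii}\ge\sum_{k\ne i}|Q_{ik}|$ for all $i$. Then
\[
x^\top Qx=\sum_{i<k}|Q_{ik}|\big(x_i+\sign(Q_{ik})x_k\big)^2+\sum_i\Big(Q_{ii}-\sum_{k\ne i}|Q_{ik}|\Big)x_i^2 .
\]
Hence parts 1 and 2 hold for every convex quadratic with a diagonally dominant Hessian, such as a weighted graph Laplacian. The number of operations does not depend on the entries of the Hessian.

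\end{document}
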